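\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\tr}{\textnormal{tr}}
\newcommand{\Ric}{\textnormal{Ric}}
\newcommand{\RR}{\textnormal{R}}
\newcommand{\Rm}{\textnormal{Rm}}
\newcommand{\diam}{\textnormal{Diam}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Eternal K\"ahler--Ricci Flows That Are Not Solitons]{Noncollapsed Eternal Solutions of the K\"ahler--Ricci Flow That Are Not Steady Solitons}
\author{Claude}
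\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct for every $k\geq3$ a complete noncollapsed eternal K\"ahler--Ricci flow with bounded curvature on a complex surface diffeomorphic to $\cO_{\BC P^1}(-k)$. Its scalar curvature is positive and attains its space-time maximum, but the flow is not a steady soliton. We also show that the constant in the Type~I scalar curvature estimate is not controlled by the K\"ahler class, Ricci curvature and diameter of the initial metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Singularities of Hamilton's Ricci flow \cite{Ham82} are studied by rescaling and passing to a limit, and Perelman's entropy \cite{Per02} guarantees that the limits are noncollapsed. For the K\"ahler--Ricci flow of Cao \cite{Cao85}, such limits are expected to describe the birational operations in the program of Song--Tian \cite{ST17}.

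A solution is \emph{eternal} if it is defined for all $t\in\BR$. Rescaling at a Type~II singularity produces a complete eternal solution with bounded curvature \cite{Ham95b}. The basic examples are the steady solitons, which include the Ricci-flat metrics. Hamilton \cite{Ham93} proved that a simply connected eternal solution with bounded positive curvature operator is a steady soliton if its scalar curvature attains its maximum, and Cao \cite{Cao97} proved the K\"ahler analogue. In dimension three, noncollapsing can replace the sign condition: a nonflat noncollapsed eternal solution with bounded curvature is the Bryant soliton \cite{Bre20}. This leads to the following problem in higher dimensions.

\begin{quote}
\emph{Let a complete noncollapsed eternal Ricci flow have bounded curvature, and suppose that its scalar curvature attains its maximum. Must it be a steady soliton? If it is K\"ahler, must it be Ricci-flat?}
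\end{quote}

The known results in the K\"ahler case point to a positive answer. Deng--Zhu \cite{DZ20} proved that such a flow is flat if its bisectional curvature is nonnegative. For symmetric flows on projective bundles, Fong \cite{Fon14}, Fong--Tran \cite{FT26} and Xiao \cite{Xia26} obtained Type~I bounds by showing that an eternal limit would lead to a collapsed steady soliton. Xiao's argument first bounds the scalar curvature through the weighted Ricci potential of Jian--Song--Tian \cite{JST23}, for a closed form adapted to the degeneration. It then uses the symmetry and the moment coordinate to control the full curvature tensor.

Without symmetry, Jian--Song \cite{JS26} proved that $|\RR|\leq C(T-t)^{-1}$ for every compact K\"ahler--Ricci flow with finite singular time $T$, where $C$ depends on the initial metric. Hence every Type~II limit of one such flow is Ricci-flat. Li--Zhang \cite{LZ26} then bounded the scalar curvature of K\"ahler--Ricci shrinkers in terms of dimension and entropy. If the constant of \cite{JS26} were uniform in the same way, eternal limits of noncollapsed sequences of compact K\"ahler--Ricci flows would be Ricci-flat too.

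We show that both questions have a negative answer, already in real dimension four. Here $\mu$ denotes Perelman's entropy.

\begin{thm}\label{thm}
For every integer $k\geq3$ there are a complex surface $M$, diffeomorphic to the total space of $\cO_{\BC P^1}(-k)$, a complete K\"ahler--Ricci flow $\omega(t)$, $t\in\BR$, on $M$, and a constant $C$ with the following properties.
\begin{enumerate}
\item $\mu(g(t),\tau)\geq-C$ for all $t\in\BR$ and $\tau>0$. In particular, the flow is noncollapsed on all scales.
\item $|\Rm|\leq C$ on $M\times\BR$, and $|\Rm|\leq C/t$ for $t>0$. At each time, $|\Rm|$ tends to zero at spatial infinity.
\item $0<\RR\leq C/(1+|t|)$, and $\RR$ attains its maximum on $M\times\BR$.
\item A generator $\Sigma$ of $H_2(M,\BZ)$ satisfies $\int_\Sigma\omega(t)=2\pi(k-2)t$. In particular, $M$ contains no compact complex curve.
\end{enumerate}
No two time slices are isometric. Thus the flow is not a steady soliton, gradient or otherwise.
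\end{thm}

Products with Euclidean spaces give counterexamples in every real dimension at least four and every complex dimension at least two. The flows are limits of the following family of compact flows, whose scalar curvature becomes arbitrarily large well before the singular time and then decreases again.

\begin{thm}\label{thmX}
Let $k\geq3$. On the Hirzebruch surface $X=\BF_{k-2}$ there are K\"ahler metrics $\omega_s(0)$, $0<s\leq s_0$, in a fixed K\"ahler class and with uniformly bounded Ricci curvature and diameter, whose K\"ahler--Ricci flows have singular time $T=(k+1)/2\geq2$ and satisfy the following, with $c,C>0$ independent of $s$.
\begin{enumerate}
\item $|\RR|\leq C/|1-t|$ for $t\in[0,3/2]$.
\item $|\Rm|\leq C/(t-1)$ for $t\in(1,3/2]$.
\item $\displaystyle\max_{X\times[0,3/2]}\RR\geq c\max_{X\times[0,3/2]}|\Rm|\geq c^2s^{-1/(k-1)}$.
\end{enumerate}
\end{thm}

So the constant of \cite{JS26} cannot be bounded in terms of the complex manifold, the K\"ahler class, and the initial Ricci curvature and diameter, even on the blow-up of $\BC P^2$ at one point. Our eternal solutions are limits of a \emph{sequence} of compact flows. We do not decide whether the eternal limits of a single compact non-K\"ahler Ricci flow are steady solitons.

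Our proof has two steps resembling those of \cite{Xia26}, but applies them at the time $t=1$, when the class is still K\"ahler. As $s\to0$, the surface degenerates to an orbifold containing a curve whose area would vanish at $t=1$. We choose the closed form in the weighted Ricci potential from the contraction of this curve, and obtain the scalar curvature bound on both sides of $t=1$. For this we use the idea of \cite{JS26} of estimating the $d^c$ of the potential modulo closed forms. We need uniform constants, and we replace their compactness argument by a differential inequality. In the second step, a circle action takes the place of Calabi symmetry. It identifies every Ricci-flat blow-up limit. Its moment map shows that no such bubble exists after $t=1$, while an invariant holomorphic function shows that a bubble cannot disappear by slowly expanding. The initial metric contains a small bubble, which must therefore be destroyed by scalar curvature comparable to its full curvature.

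The algebraic mechanism is known. Our degeneration is a semistable threefold flip which is an isomorphism on the general fiber, as studied by Mori \cite{Mor02} and Hacking--Tevelev--Urz\'ua \cite{HTU17}; see also Totaro \cite{Tot12}. Its symplectic counterparts are Biran's Lagrangian barriers \cite{Bir01} and the antiflips of Evans--Urz\'ua \cite{EU21}. The initial metrics come from a simple version of the gluing in \cite{Spo14,BR15}. Ancient and immortal Ricci flows with Ricci-flat bubbles were constructed by Deruelle--Ozuch \cite{DO24} with different methods.

Section~\ref{pre} collects the results that we quote and proves an inequality for one-forms. Section~\ref{ansatz} constructs the compact flows and bounds their scalar curvature. Section~\ref{proof} analyzes their blow-up limits and proves both theorems.

\section{Preliminaries}\label{pre}

We set $g=2\omega(\cdot,J\cdot)$, so that $\partial_t\omega=-\Ric(\omega)$ is the flow $\partial_tg=-2\Ric_g$, with $\Delta=\tr_\omega\ddbar$ and $\RR=\tr_\omega\Ric(\omega)$. We write $\square=\partial_t-\Delta$ and $d^c=\frac{\sqrt{-1}}2(\dbar-\partial)$. Then $dd^c=\ddbar$ and $|d^cu|=\frac12|du|$.

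\subsection{Entropy and One-Forms}

Let $g(t)$, $t\in[0,t_*]$, be a Ricci flow on a closed four-manifold. The conjugate heat kernel based at $(x,t_*)$ defines probability measures
\[
d\nu_\tau=(4\pi\tau)^{-2}e^{-f}dV_{g(t_*-\tau)},\qquad
\frac{d}{d\tau}\int u\,d\nu_\tau=-\int\square u\,d\nu_\tau .
\]
The average $\overline\RR(\tau)=\int\RR\,d\nu_\tau$ therefore satisfies
\begin{equation}\label{avg}
\overline\RR{}'=-2\int|\Ric|^2d\nu_\tau\leq-\tfrac12\overline\RR{}^2,
\qquad\text{and hence}\qquad \overline\RR(\tau)\leq\frac2\tau .
\end{equation}
Put $\varepsilon(\tau)=2\tau\|\Ric+\nabla^2f-\frac g{2\tau}\|_{L^2(\nu_\tau)}$. Perelman's monotonicity formula \cite{Per02} gives
\begin{equation}\label{entropy}
\mu(g(t),\tau)\geq\mu(g(0),t+\tau),\qquad
\int_0^{t_*}\varepsilon^2\,\frac{d\tau}\tau\leq-2\mu(g(0),t_*).
\end{equation}
Moreover, a lower bound for $\mu(g,\tau)$ for $\tau\leq r^2$ gives a positive lower bound for $r^{-4}\mathrm{Vol}\,B(x,r)$ whenever $\RR\leq r^{-2}$ on $B(x,r)$. Finally, Hein--Naber \cite{HN14} proved that
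\begin{equation}\label{LS}
\int u^2\log u^2\,d\nu_\tau\leq4\tau\int|\nabla u|^2d\nu_\tau
\qquad\text{if }\int u^2d\nu_\tau=1.
\end{equation}

\begin{lemma}\label{forms}
There is a universal constant $C$ such that every smooth one-form $\beta$ which is $L^2(\nu_\tau)$-orthogonal to the exact forms satisfies
\[
2\tau\int|\nabla\beta|^2d\nu_\tau\geq(3-C\varepsilon^2)\int|\beta|^2d\nu_\tau-C\tau\int|d\beta|^2d\nu_\tau .
\]
\end{lemma}

\begin{proof}
All integrals are taken against $\nu_\tau$. Normalize $\int|\beta|^2=1$, and put $a=\int|d\beta|^2$. For $\delta>0$, let $Z=(|\beta|^2+\delta^2)^{-1/2}\beta$. The weighted divergence of $\beta$ vanishes, so the weighted Weitzenb\"ock formula gives
\[
\int(\Ric+\nabla^2f)(\beta,Z)=\int\bigl(\langle d\beta,dZ\rangle-\langle\nabla\beta,\nabla Z\rangle\bigr).
\]
The differential of the map $\beta\mapsto Z$ is symmetric with eigenvalues in $[0,1/\delta]$. Hence $\langle\nabla\beta,\nabla Z\rangle\geq\delta|\nabla Z|^2$. Since $|dZ|^2\leq2|\nabla Z|^2$, the right-hand side is at most $a/(2\delta)$. Using $|Z|\leq1$ and $\langle\beta,Z\rangle\geq|\beta|-\delta$ on the left, we get $\int|\beta|\leq\varepsilon+\delta+\tau a/\delta$. Thus
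\[
\ell:=\int|\beta|\leq\varepsilon+2\sqrt{\tau a}.
\]
By Kato's inequality, \eqref{LS}, and Jensen's inequality for the measure $|\beta|^2\nu_\tau$,
\[
2\tau\int|\nabla\beta|^2\geq\int|\beta|^2\log|\beta|\geq-\log\ell .
\]
Since $0<\ell\leq1$, we have $-\log\ell\geq3-3e^6\ell^2$, and the lemma follows.
\end{proof}

\subsection{Some Classification Results}

\begin{thm}\label{ALE}
Let $N$ be a complete nonflat Ricci-flat K\"ahler surface with Euclidean volume growth.

$(1)$ \cite{And90,BKN89,CN15,Kro89} The group $\pi_1(N)$ is finite, and the universal cover $\widetilde N$ is a hyperk\"ahler ALE space with positive Euler characteristic. If its parallel holomorphic two-form $\Omega$ is exact, then $\widetilde N$ is the minimal resolution of a Kleinian singularity, and so contains a compact curve.

$(2)$ \cite{Bie99} Suppose that a circle acts effectively and isometrically on $\widetilde N$, preserving $\omega$ and $\Omega$. Then the moment map $(h,z)$ of $(\omega,\Omega)$ identifies $\widetilde N/S^1$ with $\BR\times\BC$. The action is free outside finitely many fixed points, and the metric is the ALE Gibbons--Hawking metric whose centers are the images of these points. There are at least two centers, since one center gives the flat metric.
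\end{thm}

\begin{thm}\label{shrinker}
$(1)$ \cite{Nab10,CZ11} A complete nonflat ancient Ricci flow which is noncollapsed on all scales and satisfies $|\Rm|\leq C/(1+|t|)$ has a blow-down limit, as $t\to-\infty$, which is a nonflat gradient shrinking soliton with bounded curvature.

$(2)$ \cite{BCCD24} A complete noncompact nonflat shrinking gradient K\"ahler--Ricci soliton surface with bounded curvature is biholomorphic to $\BC\times\BC P^1$, or to the blow-up of $\BC^2$ or of $\BC\times\BC P^1$ at one point. In particular, it contains a smooth rational curve of self-intersection $0$ or $-1$.
\end{thm}

\section{Ansatz}\label{ansatz}

Fix $k\geq3$ and put $m=k-1\geq2$. The constants $c,C>0$ below do not depend on $s$ or $t$.

\subsection{The Hirzebruch Surface and Its Circle Action}

Let $X$ be the blow-up of the weighted projective plane $\BP(m-1,1,1)$, with coordinates $[x:y:z]$, at the point $[1:0:0]$. Then $X=\BF_{m-1}$, with ruling $[z:y]$. Let $F$ be the fiber class and $E$ the exceptional curve, so that $E^2=1-m$ and $c_1(X)=2E+(m+1)F$. Let $L$ be the fiber $\{z=0\}$, and let $D_\infty$ be the strict transform of $\{xy=z^m\}$. This is a section in the class $E+mF$, and $D_\infty^2=k$. The integral classes orthogonal to $D_\infty$ are the multiples of $\Sigma=E-F$, and
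\begin{equation}\label{Sigma}
\Sigma^2=-k,\qquad c_1(X)\cdot\Sigma=2-k\neq0 .
\end{equation}

We consider K\"ahler--Ricci flows in the classes
\begin{equation}\label{class}
[\omega(t)]=2\pi\bigl(mD_\infty+(1-t)c_1(X)\bigr).
\end{equation}
The areas of $F$ and $E$ are $2\pi(m+2-2t)$ and $2\pi(3+(m-3)t)$. Hence the maximal existence time \cite{TZ06} is $T=1+m/2$.

The circle acts on $X$ by $[x:y:z]\mapsto[\lambda x:\lambda^{-1}y:z]$, $|\lambda|=1$. Let $\xi$ be its generator, of period $2\pi$. There are four fixed points:
\[
\begin{array}{c|c|c}
\text{point}&\text{local coordinates}&\text{weights}\\ \hline
p_-=[0:1:0]&(x/y^{m-1},\,z/y)&(m,1)\\
p=[0:0:1]&(x/z^{m-1},\,y/z)&(1,-1)\\
q=E\cap L&(y^{m-1}/x,\,z/y)&(-m,1)\\
p_+=E\cap D_\infty&(z^{m-1}/x,\,y/z)&(-1,-1)
\end{array}
\]
The other points of $L$ have stabilizer $\BZ_m$, and the action is free everywhere else.

For an invariant metric in the class \eqref{class}, define the moment map $H$ by $dH=-\iota_\xi\omega$ and $H(p)=0$. Then $\nabla H=-\frac12J\xi$, and $p_-$ and $p_+$ are the minimum and maximum of $H$. An irreducible invariant curve with trivial generic stabilizer has area $2\pi$ times the oscillation of $H$ on it. The fiber $\{y=0\}$ joins $p$ to $p_+$, and $E$ joins $q$ to $p_+$. Therefore
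\begin{equation}\label{levels}
\max_LH=\min_EH=H(q)=(m-1)(1-t).
\end{equation}

We also use the invariant holomorphic function
\[
\zeta=\frac{z^m}{z^m-xy}:X\setminus D_\infty\to\BC .
\]
Its zero divisor is $mL+E$. Its fiber over $1$ consists of two curves crossing at $p$, and every other fiber is a free $\BC^*$-orbit along which $d\zeta\neq0$. Thus each fiber is swept out by the circle orbits through one gradient line of $H$, which is broken at $q$ if $\zeta=0$ and at $p$ if $\zeta=1$. In particular, for all $a\in\BC$ and $b>0$,
\begin{equation}\label{area}
\int_{\{\zeta=a\}\cap\{|H|<b\}}\omega\leq4\pi b .
\end{equation}

\subsection{The Initial Metrics}

We first recall the local model. For $s\geq0$, let $V_s=\{xy=z^m+s\}\subset\BC^3$, and write $z^m+s=\prod_j(z-a_j)$. Define real functions $h$ and $\varrho_s$ on $V_s$ by
\[
|x|^2=\prod_j(r_j+h),\qquad|y|^2=\prod_j(r_j-h),\qquad\varrho_s=\sum_jr_j,
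\]
where $r_j=(h^2+|z-a_j|^2)^{1/2}$. As a function of $\log|x|^2$ and $z$, the function $\varrho_s$ is the Legendre transform in $h$ of the harmonic function $\sum_j(h\log(r_j+h)-r_j)$. For $s>0$, the form $\ddbar\varrho_s$ is therefore the Ricci-flat Gibbons--Hawking metric with centers $(0,a_j)$ \cite{Hit79,HKLR87}. It is isometric to $s^{1/m}\ddbar\varrho_1$, and $\varrho_1$ is comparable at infinity to the square of the distance. By the implicit function theorem, $\varrho_s$ converges smoothly away from the origin to the flat potential $\varrho_0=\frac m2(|x|^{2/m}+|y|^{2/m})$.

Now consider the family
\[
\{xy-z^m=sv\}\subset\BP(m-1,1,1,m)\times\BC
\]
with coordinates $([x:y:z:v],s)$. Along $\{[1:0:0:0]\}\times\BC$ it is locally $(\BC^2/\BZ_{m-1})\times\BC$, where $\BZ_{m-1}$ acts by scalars on the coordinates $(z,v)$. Let $\cX\to\BC$ be its blow-up along this section. It is a submersion away from the point $o=([0:0:0:1],0)$. For $s\neq0$ we identify its fiber with $X$ by eliminating $v$. In the chart $v=1$, the fiber is $V_s/\BZ_m$, and $\varrho_s$ descends to this quotient.

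The map
\[
\Phi=[v:xz:z^m:z^{m-1}y:\dots:y^m]:\cX\to\BC P^{m+2}
\]
is holomorphic and embeds $E$. Indeed, where $x=1$ its components generate the ideal $(z,v)$. Put $\vartheta=\Phi^*\omega_{FS}$, which lies in the class $2\pi D_\infty$, and put $\theta=m\vartheta$. By \eqref{class},
\[
[\theta]=[\omega(1)].
\]
These forms on $X$ depend on $s$. In the central fiber, $\Phi$ contracts the curve $\{y=z=0\}$.

\begin{prop}\label{initial}
For $0<s\leq s_0$ there are circle-invariant K\"ahler metrics $\omega_s(0)$ on $X$, in the class \eqref{class} with $t=0$, such that
\[
|\Ric|\leq C,\qquad\diam\leq C,\qquad\theta\leq C\omega_s(0),
\]
\[
\max_X|\Rm|\geq cs^{-1/m},\qquad|\nabla^l\Rm|\leq C_ls^{-(l+2)/(2m)}\quad(l\geq0).
\]
\end{prop}

\begin{proof}
Embed $\BP(m-1,1,1,m)$ by the monomials of a sufficiently divisible degree. Let $\eta$ be the pullback of the Fubini--Study form to $\cX$, scaled so that its class on $X$ is $2\pi(m-1)(E+(m-1)F)$. On each fiber, $\eta$ is positive away from $o$ and $E$, and its kernel along $E$ is $TE$. Hence $\eta+3\vartheta$ is positive on all fibers away from $o$. Its class is $2\pi(mD_\infty+c_1(X))$.

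In the chart $v=1$ we have $\eta+3\vartheta=\ddbar\psi$. Here $\psi\geq0$ is a smooth proper invariant function on $\BC^3$ which vanishes only at the origin. Choose $\delta>0$ so small that $\delta(1+\varrho_s)\leq\frac12$ on $\{\psi\leq1\}$. On this set, replace $\psi$ by a regularized maximum of $\psi$ and $\delta(1+\varrho_s)$. We take it equal to $\psi$ near $\{\psi=1\}$ and to $\delta(1+\varrho_s)$ on $\{\psi\leq\delta/2\}$. This defines an invariant K\"ahler metric $\omega_s(0)$ in the same class.

For a fixed small $\delta'>0$ and all small $s$, we have $\omega_s(0)=\delta\ddbar\varrho_s$ on $W_s=\{\varrho_s\leq\delta'\}$. Outside $W_s$, the metrics converge smoothly as $s\to0$ to a K\"ahler metric on a compact smooth part of the central fiber. The curvature and diameter estimates follow from this and from the scaling of $V_s$. Finally, $|dx|^2+|dy|^2+|dz|^2$ is subharmonic on the Ricci-flat region $W_s$ and uniformly bounded on its boundary. Hence $\theta\leq C\omega_s(0)$ on $W_s$ as well as outside it.
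\end{proof}

\subsection{Geometry along the K\"ahler--Ricci Flow}

Let $\omega(t)=\omega_s(t)$ be the flow starting from $\omega_s(0)$. It is circle-invariant by uniqueness, and we consider it only for $t\in[0,3/2]$. The bounds for the initial Ricci curvature, diameter and volume give a uniform Sobolev inequality. Together with \eqref{entropy} and the maximum principle, this yields
\begin{equation}\label{mu}
\RR\geq-C,\qquad\mu(g_s(t),\tau)\geq-C\quad\text{for }0<\tau\leq2 .
\end{equation}

Let $U_0$ be the function of mean zero with $\ddbar U_0=\omega(0)-\theta-\Ric(\omega(0))$. Since $|\Delta U_0|\leq C$, the standard Green's function and gradient estimates under Ricci curvature and diameter bounds give
\begin{equation}\label{U0}
|U_0|+|\nabla U_0|\leq C .
\end{equation}
Define $U$ by $U(0)=U_0$ and $\partial_tU=2-(1-t)\RR$. Since $\partial_t\Ric(\omega)=\ddbar\RR$, we have
\begin{equation}\label{U}
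\ddbar U=\omega-\theta-(1-t)\Ric(\omega),\qquad\square U=\tr_\omega\theta .
\end{equation}
This is the weighted Ricci potential of \cite{JST23}, in the normalization of \cite{JS26}, with the singular time replaced by $1$.

\begin{lemma}\label{schwarz}
On $X\times[0,3/2]$ we have
\[
\tr_\omega\theta\leq C,\qquad\square\,\tr_\omega\theta\leq C-c|\nabla\tr_\omega\theta|^2,\qquad d_{g(t)}(p,D_\infty)\geq c .
\]
\end{lemma}

\begin{proof}
We first show that $|U|\leq C$. The lower bound follows from $\square U\geq0$. For $t\leq1$, the upper bound follows from $\partial_tU\leq C$.

For $t\geq1$ we use the flipped family and the smoothing argument of \cite{ST17}. In $\BC P^{m+2}\times\BC P^1\times\BC$, with coordinates $([v:u_0:\dots:u_{m+1}],[a:b],s)$, consider the equations
\[
bu_0=a(u_1+sv),\qquad bu_j=au_{j+1}\quad(1\leq j\leq m).
\]
They have rank $m+1$ for every $([a:b],s)$. Hence they define a $\BC P^1$-bundle over $\BC P^1\times\BC$, which is a smooth family of surfaces even at $s=0$. For $s\neq0$, the map $(\Phi,[z:y])$ identifies $X$ with the surface over $s$. Let $\sigma\in2\pi F$ be the pullback of the Fubini--Study form of $\BC P^1$. Then $\vartheta+\sigma$ is a smooth family of K\"ahler forms, including at $s=0$. Since $c_1(X)=2D_\infty-(m-1)F$, there are volume forms $\Upsilon=\Upsilon_s$ with
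\[
\Ric(\Upsilon)=2\vartheta-(m-1)\sigma,\qquad c\Upsilon\leq(\vartheta+\sigma)^2\leq C\Upsilon .
\]

For $\tau=t-1\in[0,1/2]$, set
\[
\chi=(m-2\tau)\vartheta+(m-1)\tau\sigma,\qquad
\varphi(t)=U(1)+\int_1^t\log\frac{\omega^2}{\Upsilon}\,dt' .
\]
Then $\omega=\chi+\ddbar\varphi$ and $U=\varphi-\tau\dot\varphi+2\tau$. Since $c\tau^2\Upsilon\leq\chi^2\leq C\Upsilon$ and $\log\tau$ is integrable, the maximum principle gives $|\varphi|\leq C$. Using $\chi+\tau\dot\chi\geq0$, we compute
\[
\square(\tau\dot\varphi+2\varphi)=3\dot\varphi-4+\tr_\omega(2\chi+\tau\dot\chi)\geq3\dot\varphi-4+c\tau e^{-\dot\varphi/2}.
\]
At a minimum of $\tau\dot\varphi+2\varphi$ with $\tau>0$, this gives $c\tau e^{-\dot\varphi/2}\leq4-3\dot\varphi$, and so $\tau\dot\varphi\geq-C$ there. Thus $\tau\dot\varphi\geq-C$ everywhere, and $U\leq C$.

The parabolic Schwarz lemma for $\Phi$ states that $\square\log\tr_\omega\theta\leq C_0\tr_\omega\theta$, where $C_0$ depends only on the target. By \eqref{U}, the function $\log\tr_\omega\theta-C_0U$ is a subsolution, so $\tr_\omega\theta\leq C$. The second inequality follows by expanding $\square\log\tr_\omega\theta$. Finally, $\Phi$ is uniformly Lipschitz, it maps $D_\infty$ into $\{v=0\}$, and $\Phi(p)=[-1:0:s:0:\dots:0]$. This gives the distance bound.
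\end{proof}

The next function will measure the size of a bubble. In the chart $z=1$ we have $\zeta=1/(1-xy)$, so $p$ is a nondegenerate critical point of $\zeta$. Define
\[
\kappa_s(t)=|\nabla^2\zeta|_{g_s(t)}(p).
\]
The vectors $\partial_x$ and $\partial_y$ have different weights, so they are orthogonal at $p$. Hence $\kappa_s$ is a constant multiple of $\det(\omega_{i\bar j})^{-1/2}(p)$, and $\frac d{dt}\log\kappa_s=\frac12\RR(p,t)$. By \eqref{mu}, there is $c_1\in(0,1)$ such that
\begin{equation}\label{kappa}
\kappa_s(t'')\geq c_1\kappa_s(t')\qquad\text{for }0\leq t'\leq t''\leq3/2 .
\end{equation}

\subsection{Estimate of the Scalar Curvature}

The quantity $Q$ in the next proof, and the reduction of the scalar curvature bound to it, are due to Jian--Song \cite{JS26}.

\begin{prop}\label{scalar}
We have $|1-t|\,|\RR|\leq C$ on $X\times[0,3/2]$.
\end{prop}

\begin{proof}
Only the upper bound needs proof. Fix $(x,t_*)$ with $t_*>0$ and $\lambda=|1-t_*|>0$, and let $\nu_\tau$ be based at this point. Put $b(\tau)=\int|\nabla\tr_\omega\theta|^2d\nu_\tau$. Integrating the second inequality of Lemma~\ref{schwarz} gives $\int_0^{t_*}b\,d\tau\leq C$.

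Let $\beta=d^cU-dw$. At any time at which $\square w=0$, the Bochner formula and \eqref{U} give $\square|\beta|^2=-2|\nabla\beta|^2+2\langle\beta,d^c\tr_\omega\theta\rangle$. Hence
\begin{equation}\label{energy}
\frac d{d\tau}\int|\beta|^2d\nu_\tau\geq2\int|\nabla\beta|^2d\nu_\tau-\Bigl(b\int|\beta|^2d\nu_\tau\Bigr)^{1/2}.
\end{equation}
Moreover, for every $w$,
\begin{equation}\label{dbeta}
d\beta=\omega-\theta-(1-t)\Ric(\omega).
\end{equation}
Define
\[
Q(\tau)=\min_{w\in C^\infty(X)}\int|d^cU-dw|^2d\nu_\tau .
\]
By \eqref{U0}, $Q(t_*)\leq C$. Assume first that $t_*\geq1/3$, and set $\tau_0=\lambda/2\leq t_*$.

We claim that $Q(\tau_0)\leq C\tau_0$. The minimizing form $\beta$ is orthogonal to the exact forms and depends smoothly on $\tau>0$, by elliptic theory. By this orthogonality, $\partial_tw$ does not contribute to $Q'$. So we may compute $Q'$ as if $\square w=0$. Then \eqref{energy}, the inequality $\sqrt{bQ}\leq Q/\tau+\tau b$, and Lemma~\ref{forms} give
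\[
Q'\geq(2-C\varepsilon^2)\frac Q\tau-C\int|d\beta|^2d\nu_\tau-\tau b .
\]
For $\tau\geq\tau_0$ we have $|1-(t_*-\tau)|\leq3\tau$, so $|d\beta|^2\leq C+C\tau^2|\Ric|^2$. The integral $\int\varepsilon^2d\tau/\tau$ is bounded by \eqref{entropy} and \eqref{mu}. We multiply by the integrating factor $\tau^{-2}\exp(C\int_0^\tau\varepsilon^2d\tau'/\tau')$ and use \eqref{avg} to obtain
\[
\frac{Q(\tau_0)}{\tau_0^2}\leq CQ(t_*)+C\int_{\tau_0}^{t_*}\Bigl(\frac1{\tau^2}-\overline\RR{}'+\frac b\tau\Bigr)d\tau\leq\frac C{\tau_0}.
\]
This proves the claim.

Now let $w$ solve the heat equation on $[t_*-\tau_0,t_*]$, starting from the minimizer for $Q(\tau_0)$. Put $I(\tau)=\int|\beta|^2d\nu_\tau$. By \eqref{energy},
\[
(e^{\tau/\tau_0}I)'\geq2\int|\nabla\beta|^2d\nu_\tau-3\tau_0b\qquad(0<\tau\leq\tau_0).
\]
Hence $\int_0^{\tau_0}\!\int|\nabla\beta|^2d\nu_\tau d\tau\leq C(Q(\tau_0)+\tau_0)$. On this time interval $|1-t|\geq\lambda/2$, so \eqref{dbeta} gives $\lambda^2|\Ric|^2\leq C(1+|\nabla\beta|^2)$. By \eqref{avg},
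\begin{equation}\label{last}
\RR(x,t_*)\leq\overline\RR(\tau_0)+C\lambda^{-2}\bigl(Q(\tau_0)+\tau_0\bigr),
\end{equation}
and the right-hand side is at most $C/\lambda$.

If $t_*<1/3$, the proof of \eqref{last} applies with $\tau_0=t_*$. In this case $\lambda\geq2/3$, and $\overline\RR(t_*)$ and $Q(t_*)$ are bounded by the initial estimates.
\end{proof}

\section{Proof of the Main Theorems}\label{proof}

\subsection{Basic Setup}

By a \emph{blow-up limit} we mean a complete smooth pointed Cheeger--Gromov limit $(N,g_N,J_N)$ of K\"ahler manifolds
\[
(X,\Lambda_ig_{s_i}(t_i),J,x_i),\qquad t_i\in[0,3/2],\quad\Lambda_i\to\infty .
\]
By \eqref{mu}, $\mu(g_N,\tau)\geq-C$ for all $\tau>0$. In particular, a Ricci-flat blow-up limit has Euclidean volume growth. We use the convergence maps to regard compact subsets of $N$ as subsets of $X$, and we pass to subsequences freely. Local holomorphic coordinates for $J_N$ are smooth limits of local holomorphic coordinates for $J$. So the classical convergence theorems of complex analysis apply.

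\begin{lemma}\label{cycles}
A Ricci-flat blow-up limit contains no compact curve. A blow-up limit with $t_i\to1$ contains no smooth rational curve of self-intersection $0$ or $-1$.
\end{lemma}

\begin{proof}
Let $A\subset N$ be a compact curve, and let $A_i\in H_2(X,\BZ)$ be its image. For large $i$ we have $A_i^2=A^2$ and $c_1(X)\cdot A_i=c_1(N)\cdot A$. The number $[\omega(t_i)]\cdot A_i$ is positive and tends to zero. In both cases of the lemma, $(1-t_i)\,c_1(X)\cdot A_i\to0$. By \eqref{class}, the integer $D_\infty\cdot A_i$ vanishes for large $i$. So $A_i$ is a nonzero multiple of $\Sigma$. Then \eqref{Sigma} gives $c_1(N)\cdot A\neq0$ and $A^2\leq-3$, which proves both statements.
\end{proof}

Suppose that $p$ stays at bounded distance from $x_i$ in the rescaled metrics. The Killing field $\xi$ vanishes at $p$ and has fixed weights there, so it converges to the generator of a circle action on $N$. The rescaled moment maps $H_i=\Lambda_iH$ converge as well. By Lemma~\ref{schwarz}, every compact subset of $N$ is disjoint from $D_\infty$ for large $i$.

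\begin{lemma}\label{zeta}
If $p$ stays at bounded distance from $x_i$ and $\liminf\Lambda_i(1-t_i)>0$, then $\zeta$ subconverges locally smoothly to an invariant holomorphic function $\zeta_\infty$ on $N$.
\end{lemma}

\begin{proof}
By \eqref{area}, the curves $\{\zeta=0\}$ and $\{\zeta=1\}$ have locally bounded rescaled area. By Bishop's compactness theorem, their union subconverges to an analytic curve $Z\subset N$. On each compact subset of the connected set $N\setminus Z$, the function $\zeta$ eventually omits $0$ and $1$. By Montel's theorem, it subconverges on $N\setminus Z$ either to a holomorphic function or to $\infty$.

A ball of fixed small rescaled radius about $p$ contains no zero of $\zeta$. Indeed, it misses $E$ because $H_i\geq c$ on $E$ by \eqref{levels}. It misses $L$ because $p$ is the only fixed point of $\BZ_m$ within the injectivity radius at $p$. In this ball choose a holomorphic disc through $p$ whose boundary avoids $Z$. Since $\zeta(p)=1$, the minimum principle excludes the limit $\infty$. The maximum principle, applied to families of discs with boundaries disjoint from $Z$, now bounds $\zeta$ locally near $Z$.
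\end{proof}

\subsection{Ricci-Flat Blow-up Limits}

\begin{prop}\label{bubble}
There is $c_0=c_0(m)>0$ such that every nonflat Ricci-flat blow-up limit $N$ has the following properties, after passing to a subsequence.
\begin{enumerate}
\item The point $p$ stays at bounded distance from $x_i$, and $\widetilde N$ is homothetic to $V_1$.
\item $\Lambda_i(1-t_i)\to+\infty$.
\item The function $\zeta$ converges to a surjective holomorphic function $N\to\BC$.
\item $\Lambda_i^{-1}\kappa_{s_i}(t_i)\to c_0\max_N|\Rm|$.
\end{enumerate}
\end{prop}

\begin{proof}
We first locate $p$. Choose $\lambda_i>0$ such that $|\xi|+|\nabla\xi|=\lambda_i$ at $x_i$ in the rescaled metric. Then $\xi/\lambda_i$ subconverges to a nonzero holomorphic Killing field $\xi_\infty$ on $N$, which we lift to $\widetilde N$. By Lemma~\ref{cycles} and Theorem~\ref{ALE}(1), the form $\Omega$ is not exact. The form $\mathcal L_{\xi_\infty}\Omega$ is exact and is a constant multiple of $\Omega$, so it vanishes.

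The isometry group of the nonflat ALE space $\widetilde N$ is compact, so the closure of the flow of $\xi_\infty$ is a torus. Its fixed set has the same Euler characteristic as $\widetilde N$ \cite{Bre72}, and is therefore nonempty. At a zero, $\nabla\xi_\infty$ is a nonzero element of $\mathfrak{su}(2)$, and so is invertible. Hence every zero of $\xi_\infty$ in $N$ is a limit of zeros of $\xi$, whose weights divided by $\lambda_i$ converge to a pair $(a,-a)$ with $a\neq0$. Among the four fixed points, only $p$ has weights with sum zero. Thus $p$ stays at bounded distance, its limit is the only zero of $\xi_\infty$ in $N$, and $\lambda_i$ has a positive finite limit. We may therefore take $\lambda_i=1$. Then $\xi_\infty$ generates effective circle actions on $N$ and $\widetilde N$, and Theorem~\ref{ALE}(2) applies.

Next we identify $\widetilde N$. The deck group $G$ commutes with the circle, preserves $\omega$, and multiplies $\Omega$ by a character. After translating $z$, it acts on $\BR\times\BC$ by rotations about the axis $\{z=0\}$. It permutes the centers simply transitively, because $\xi_\infty$ has exactly one zero in $N$. Hence $G$ is cyclic of some order $l\geq2$. The centers form a regular $l$-gon about the axis in a level plane of $h$, which we normalize to be $\{h=0\}$. Then $H_i\to h$.

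The group $G$ acts freely on each circle orbit over the axis. So every point $n\in N$ over the axis has stabilizer exactly $\BZ_l$. The $\BZ_l$-orbit of the corresponding point of $X$ has rescaled diameter tending to zero. Its center of mass $n_i$ is fixed by $\BZ_l$, and $n_i\to n$. Since $\xi_\infty(n)\neq0$, the point $n_i$ is not fixed by the whole circle for large $i$. Hence $n_i\in L$ and $l$ divides $m$. In turn $n$ is fixed by $\BZ_m$, so $l=m$. This proves (1). The value $h(n)=\lim H_i(n_i)$ is arbitrary, while $H_i(n_i)\leq(m-1)\Lambda_i(1-t_i)$ by \eqref{levels}. This proves (2).

It remains to identify the limit $\zeta_\infty$ given by Lemma~\ref{zeta}. Let $\zeta_N$ be the constant multiple of $z^m$ which equals $1$ at the centers. Each fiber of $z$ on $V_1$ is connected and is a finite union of orbits of the complexified action. Hence $\zeta_\infty=\Psi\circ\zeta_N$ for an entire function $\Psi$. We have $\Psi(1)=1$ because $\zeta(p)=1$, and $\Psi(0)=0$ because $\zeta(n_i)=0$.

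Let $a\notin\{0,1\}$. The divisors of $\zeta-a$ converge as currents to the divisor of $\zeta_\infty-a$. By \eqref{area}, the latter has area at most $4\pi$ in $\{|h|<1\}$. But for each $a'\notin\{0,1\}$, the fiber $\{\zeta_N=a'\}$ consists of free orbits and crosses every level of $h$. So it already has area $4\pi$ in $\{|h|<1\}$. Therefore $\Psi$ takes each value $a\notin\{0,1\}$ at most once. It follows that $\Psi$ is affine, and so is the identity.

Thus $\zeta_\infty=\zeta_N$, which proves (3), and $\Lambda_i^{-1}\kappa_{s_i}(t_i)\to|\nabla^2\zeta_N|(p)$. The ratio of this positive number to $\max_N|\Rm|$ is scale invariant and can be computed on $V_1$. This proves (4).
\end{proof}

\subsection{Estimates of the Full Curvature Tensor}

Write
\[
K_s(t)=\max_X|\Rm(g_s(t))|,\qquad K_s^*=\max_{[0,3/2]}K_s,\qquad R_s^*=\max_{X\times[0,3/2]}\RR .
\]
Throughout, \eqref{mu} supplies the injectivity radius bound in Hamilton's compactness theorem \cite{Ham95a}.

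\begin{prop}\label{after}
We have $K_s(t)\leq C/(t-1)$ for $1<t\leq3/2$.
\end{prop}

\begin{proof}
Otherwise there are $s_i$, and times $t_i$ maximizing $(t-1)K_{s_i}(t)$ on $[1,3/2]$, such that $\Lambda_i=K_{s_i}(t_i)$ satisfies $\Lambda_i(t_i-1)\to\infty$. On $[(1+t_i)/2,t_i]$ we have $K_{s_i}\leq2\Lambda_i$. On the same interval $|\RR|/\Lambda_i\to0$, by Proposition~\ref{scalar}. Rescaling by $\Lambda_i$ at points of maximal curvature gives a nonflat ancient limit with $\RR\equiv0$. It is Ricci-flat, since $\square\RR=2|\Ric|^2$. This contradicts Proposition~\ref{bubble}(2).
\end{proof}

The next proposition is the step that produces a smooth limit with nonzero scalar curvature.

\begin{prop}\label{compare}
For all sufficiently small $s$, we have $R_s^*\geq cK_s^*$.
\end{prop}

\begin{proof}
By Proposition~\ref{initial}, $K_s^*\geq cs^{-1/m}\to\infty$. That proposition and Shi's estimates, in the form that includes initial derivative bounds, give $|\nabla^l\Rm|\leq C_l(K_s^*)^{1+l/2}$ on $X\times[0,3/2]$.

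Suppose that $s_i\to0$ and $R_{s_i}^*/K_{s_i}^*\to0$. Let $t_i$ be any times with $\Lambda_i=K_{s_i}(t_i)\geq\frac{c_1}2K_{s_i}^*$, where $c_1$ is the constant in \eqref{kappa}. Rescale by $\Lambda_i$ at points of maximal curvature at time $t_i$. A subsequence converges, on a time interval of positive length, to a flow with $\RR\equiv0$. This limit is Ricci-flat and has $\max|\Rm|=1$. By Proposition~\ref{bubble}(4), along a subsequence,
\begin{equation}\label{ratio}
\kappa_{s_i}(t_i)/K_{s_i}(t_i)\to c_0 .
\end{equation}

Choose $t_i'$ with $K_{s_i}(t_i')=K_{s_i}^*$. By Proposition~\ref{after}, $K_{s_i}(3/2)$ is bounded. So for large $i$ there is $t_i''>t_i'$ with $K_{s_i}(t_i'')=\frac{c_1}2K_{s_i}^*$. Applying \eqref{ratio} to both sequences gives $\kappa_{s_i}(t_i'')/\kappa_{s_i}(t_i')\to c_1/2$. This contradicts \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX}]
After decreasing $s_0$, this follows from Propositions~\ref{initial}, \ref{scalar}, \ref{after} and~\ref{compare}.
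\end{proof}

\subsection{The Eternal Limit}

Choose $s_i\to0$, put $R_i=R_{s_i}^*\to\infty$, and define
\[
g_i(t)=R_i\,g_{s_i}(1+t/R_i),\qquad t\in[-R_i,R_i/2].
\]
By Theorem~\ref{thmX} and \eqref{mu}, these flows satisfy
\begin{equation}\label{rescaled}
|\Rm|\leq\frac C{1+\max\{t,0\}},\qquad-\frac C{R_i}\leq\RR\leq\min\Bigl\{1,\frac C{|t|}\Bigr\},
\end{equation}
and their injectivity radii are uniformly bounded below. So for any base points $x_i$, a subsequence converges to a complete eternal K\"ahler--Ricci flow $(M,g(t))$. This limit satisfies $\mu(g(t),\tau)\geq-C$ for all $t$ and $\tau$. It is noncompact because the volumes tend to infinity. We determine its topology in two steps.

\medskip
\paragraph*{\bfseries Part I: Near the Fixed Point}

\begin{lemma}\label{near}
Suppose that the limit $(M,g(t))$ is not flat. For every $a>0$ there is $r>0$ such that, for all large $i$, the ball $B_{g_i(-1)}(x_i,r)$ contains $p$ and meets every fiber $\{\zeta=a'\}$ with $|a'|\leq a$.
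\end{lemma}

\begin{proof}
Let $K(t)=\sup_M|\Rm(g(t))|$. We claim that $|t|K(t)$ is unbounded as $t\to-\infty$. Otherwise Theorem~\ref{shrinker} gives a blow-down of $M$ containing a smooth rational curve of self-intersection $0$ or $-1$. By a diagonal argument, this blow-down is a blow-up limit of the flows $g_s$ along times tending to $1$. This contradicts Lemma~\ref{cycles}.

For each $j$, start with a time $t<-j$ such that $|t|K(t)\geq j$. If some $t'\in[t-j/K(t),t]$ has $K(t')>2K(t)$, replace $t$ by $t'$. This process stops because $K$ is bounded. Call the final time $\tau_j$, put $K_j=K(\tau_j)$, and choose $y_j\in M$ with $|\Rm|(y_j,\tau_j)\geq K_j/2$. We have $|\tau_j|K_j\to\infty$ and $0\leq\RR\leq C/|t|$. Hence $(M,K_jg(\tau_j),y_j)$ subconverges to a nonflat Ricci-flat surface $N$.

Suppose that the lemma fails for some $a$. For fixed $j$, the metrics $g_i(\tau_j)$ and $g_i(-1)$ are uniformly equivalent by \eqref{rescaled}. So there is $r_j$ such that
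\[
B_{K_jg_i(\tau_j)}(y_j,j)\subset B_{g_i(-1)}(x_i,r_j)\qquad\text{for all large }i.
\]
Choose $i(j)$ for which the conclusion fails with $r=r_j$. We take it so large that $(X,K_jg_{i(j)}(\tau_j),y_j)$ exhibits $N$ as a blow-up limit. By Proposition~\ref{bubble}(1), (3) and Hurwitz's theorem, along a subsequence a ball of fixed radius about $y_j$ in this metric contains $p$ and meets every fiber $\{\zeta=a'\}$ with $|a'|\leq a$. This contradicts the choice of $i(j)$.
\end{proof}

\paragraph*{\bfseries Part II: Far away from the Fixed Point}

\begin{prop}\label{far}
If $(M,g(t))$ is not flat, then $M$ is diffeomorphic to $\cO_{\BC P^1}(-k)$. The convergence maps take a generator of $H_2(M,\BZ)$ to $\pm\Sigma$.
\end{prop}

\begin{proof}
We work with the metrics $g_i(-1)$. By Lemma~\ref{near} we may take $p$ as the base point. Then $H_i\to H_\infty$, and $\zeta\to\zeta_\infty$ by Lemma~\ref{zeta}. The function $\zeta_\infty$ is nonconstant by Lemma~\ref{near}. We also have $H_i(q)=m-1$ and $H_i(p_\pm)\to\pm\infty$.

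We first show that for each $a$ there is $r'$ such that
\begin{equation}\label{proper}
\{|H_i|\leq a,\ |\zeta|\leq a\}\subset B_{g_i(-1)}(p,r')\qquad\text{for all large }i.
\end{equation}
The geometry is uniformly bounded, so a sufficiently short circle orbit has a center of mass, which is a fixed point. Hence $|\nabla H_i|=\frac12|\xi|\geq c$ outside the unit balls about the four fixed points. Let $n$ lie in the set on the left of \eqref{proper}. By Lemma~\ref{near}, the fiber of $\zeta$ through $n$ contains a point $n'$ at bounded distance from $p$, and $H_i(n')$ is bounded. Rotating $n'$ does not change its distance from $p$. So we may assume that a possibly broken gradient line joins $n'$ to $n$. The part of this line outside the four unit balls has length at most $|H_i(n)-H_i(n')|/c$. This proves \eqref{proper}. In particular, $P=H_\infty^2+|\zeta_\infty|^2$ is a proper function on $M$.

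Next we show that all critical values of $P$ are less than $m^2$. Since $d\zeta_\infty(\nabla H_\infty)=0$, a critical point satisfies
\[
H_\infty\,dH_\infty=0,\qquad d|\zeta_\infty|^2=0 .
\]
By the center of mass argument, every zero of $dH_\infty$ is the limit of $p$ or of $q$. Thus $H_\infty\in\{0,m-1\}$ at a critical point. At a point with $|\zeta_\infty|>1$ we have $\xi_\infty\neq0$, and we may choose a small holomorphic disc transverse to $\xi_\infty$. The derivative of $\zeta$ along it has no zeros. Also $\zeta_\infty$ is not constant on it, because $\zeta_\infty$ is invariant and nonconstant. By Hurwitz's theorem, $d\zeta_\infty\neq0$ at this point. Hence every critical point has $|\zeta_\infty|\leq1$ and $P\leq(m-1)^2+1<m^2$. It follows that $M$ is diffeomorphic to $\{P<m^2\}$.

The same reasoning applies to $X\setminus D_\infty$. Choose a smooth function $f_i$ on $(H_i(p_-),H_i(p_+))$ which equals $u^2$ for $|u|\leq2m$, satisfies $uf_i'(u)>0$ for $u\neq0$, and tends to $+\infty$ at both endpoints. Then $f_i(H_i)+|\zeta|^2$ is proper on $X\setminus D_\infty$, and its critical values are less than $m^2$. So $X\setminus D_\infty$ is diffeomorphic to $\{H_i^2+|\zeta|^2<m^2\}$, and the inclusion of this set is a homotopy equivalence. By \eqref{proper} and smooth convergence, this set is isotopic to $\{P<m^2\}$ for large $i$.

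Finally, $X\setminus D_\infty$ is the complement of a section of self-intersection $k$ in a $\BC P^1$-bundle over $\BC P^1$. It is therefore diffeomorphic to $\cO_{\BC P^1}(-k)$. Its zero section is orthogonal to $D_\infty$ and meets $F$ once, so it represents $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Choose $(x_i,t_i)$ at which the scalar curvature of $g_i$ equals its maximum $1$. By \eqref{rescaled}, the times $t_i$ are bounded. Let $(M,g(t))$ be a limit based at $x_i$. It satisfies (1) and the curvature bounds in (2). It also satisfies $0\leq\RR\leq\min\{1,C/|t|\}$, and the value $1$ is attained. In particular, it is not flat, and Proposition~\ref{far} gives its diffeomorphism type.

By \eqref{class} and \eqref{Sigma}, the K\"ahler form of $g_i(t)$ has integral $2\pi(k-2)t$ over $\Sigma$. This passes to the limit. Thus $\omega(0)$ is exact and $M$ has no compact curve, which proves (4). Since $c_1(M)\cdot\Sigma\neq0$, no time slice is Ricci-flat. If $\RR$ vanished at some point, the strong maximum principle would make all earlier slices Ricci-flat. Hence $\RR>0$, which proves (3).

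Suppose that $|\Rm|$ does not tend to zero at spatial infinity at some time. A diagonal argument then gives a nonflat limit of the flows $g_i$ whose base points have unbounded distance from $p$. This contradicts Lemma~\ref{near}, and so (2) holds.

Finally, suppose that $g(t')$ and $g(t'')$ are isometric for some $t'<t''$. Complete Ricci flows with bounded curvature are determined by their initial metrics \cite{CZ06}. So the positive function $t\mapsto\sup_M\RR(\cdot,t)$ would be periodic for $t\geq t'$, contrary to (3).
\end{proof}

\end{document}
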